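\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}{Problem}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\mesh}{mesh}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\asrk}{asrk}

\begin{document}

\title[Dehn functions vs.\ higher isoperimetric inequalities]{Almost Euclidean Dehn functions vs.\ higher isoperimetric inequalities}
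\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete length space with at most Euclidean Dehn function is CAT(0), and hence satisfies Euclidean isoperimetric inequalities in all dimensions. We determine what remains of the second conclusion when the constant $\frac1{4\pi}$ is perturbed. If the constant is close to $\frac1{4\pi}$, then the exponent of the filling function for $k$-cycles is close to $\frac{k+1}k$ or to $1$. If the constant is asymptotically at most $\frac1{4\pi}$, then the exponent equals $\frac{k+1}k$ below the asymptotic rank and $1$ from the rank on. No properness, finite dimension or coning inequality is assumed. The same dichotomy holds in every metric space whose asymptotic cones are uniformly Lipschitz $k$-connected. Conformally flat examples show that the Euclidean inequalities themselves do not survive either perturbation.
\end{abstract}

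\maketitle

\section{Introduction}

\subsection{Main result}
Let $X$ be a complete length space and $\delta_X$ its Dehn function. As in \cite{SW}, curves are filled by Sobolev discs and area means inscribed Riemannian area, which is the usual area in a Riemannian manifold. We put
\[c(X)=\limsup_{r\to\infty}\frac{\delta_X(r)}{r^2}.\]

By theorems of Lytchak--Wenger \cite{LW18} and Stadler--Wenger \cite{SW}, the bound $\delta_X(r)\le r^2/4\pi$ for all $r$ forces $X$ to be CAT(0). This condition on curves therefore controls cycles of every dimension: a $k$-cycle of mass $v$ has a filling of mass at most $Cv^{(k+1)/k}$ \cite{Gro83,Wen05}, even with the Euclidean value of $C$ \cite{OAI26,Lyt26}.

The first implication is stable. If $c(X)$ is close to $\frac1{4\pi}$, then large triangles satisfy the CAT(0) comparison up to a small fraction of their perimeter \cite{Wen19,SW}, and Wenger proposed in \cite{Wen19} to study the geometry of such spaces. The proofs of the second implication break down under an error of this size, since it gives no control on the cone over a small simplex. We show that the exponents in the higher isoperimetric inequalities are nevertheless stable, and that the inequalities are not.

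We measure fillings with Vietoris--Rips chains. A \emph{$k$-chain} is an integer combination $c$ of oriented $(k+1)$-point subsets of $X$. Its \emph{size} $|c|$ is the sum of the absolute values of the coefficients, and its \emph{mesh} is the largest diameter of its simplices. The \emph{filling exponent} $\beta_k(X)$ is the infimum of all $\beta\ge1$ with the following property. For every $a>0$ there are $b,C$ such that each $k$-cycle $z$ of mesh at most $a$ bounds a chain of mesh at most $b$ and size at most $C|z|^\beta$.

This number is a quasi-isometry invariant. For a group of type $F_{k+1}$ it is the growth exponent of the homological filling function for $k$-cycles, which for $k\ge2$ also bounds the homotopical $k$-dimensional Dehn function \cite{ABDY13}.

\begin{introthm}\label{thm_main}
For all $k\ge1$ and $\eta>0$ there is $\eps>0$ such that every complete length space $X$ with $c(X)\le\frac1{4\pi}+\eps$ satisfies
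\[\beta_k(X)\le1+\eta\qquad\text{or}\qquad\Big|\beta_k(X)-\frac{k+1}k\Big|\le\eta .\]
\end{introthm}

In particular, $X$ satisfies an isoperimetric inequality for $k$-cycles with almost Euclidean exponent. Earlier bounds obtained from the topology of asymptotic cones \cite{Gro93,Ril03} are polynomial, of uncontrolled degree.

\subsection{The borderline constant}
If $c(X)\le\frac1{4\pi}$, then all asymptotic cones of $X$ are CAT(0) \cite{Wen19,SW}. For a space with CAT(0) cones, the \emph{asymptotic rank} $\asrk X$ is the supremum of the geometric dimensions \cite{Kle99} of its cones. In this case we find all exponents.

\begin{introthm}\label{thm_rank}
Let $X$ be a complete length space with $c(X)\le\frac1{4\pi}$ or, more generally, a metric space all of whose asymptotic cones are CAT(0). Then for every $k\ge1$,
\[\beta_k(X)=\begin{cases}\frac{k+1}k&\text{if }k<\asrk X,\\ 1&\text{if }k\ge\asrk X.\end{cases}\]
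\end{introthm}

The theorem applies to all asymptotically CAT(0) groups in the sense of Kar \cite{Kar11}, a class which contains the mapping class groups \cite{DMS25}.

Gromov \cite{Gro93} predicted linear fillings from the rank on in cocompact CAT(0) spaces. Wenger \cite{Wen11} obtained sub-Euclidean inequalities in spaces with coning inequalities. Exponents $1+\eta$ were obtained in CAT(0) spaces of rank two in \cite{DLPS25,LSU25}, where the result for general cycles assumes finite asymptotic Nagata dimension. Linear inequalities are now known for CAT(0) spaces under additional hypotheses \cite{Pet26,Coc26}, and they fail in general \cite{Sta26}. Theorem~\ref{thm_rank} gives the predicted exponents without such hypotheses, and asks for non-positive curvature only in the limit.

\subsection{Generalizations}
A metric space $Y$ is \emph{Lipschitz $k$-connected with constant $A_0$} if, for $0\le j\le k$, every $\la$-Lipschitz map $S^j\to Y$ has an $A_0\la$-Lipschitz extension to the unit ball. CAT(0) spaces have this property for all $k$, with a universal constant.

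\begin{introthm}\label{thm_cones}
Let $X$ be a metric space whose asymptotic cones are all Lipschitz $k$-connected with the same constant. Then $\beta_k(X)=\frac{k+1}k$ or $\beta_k(X)=1$.
\end{introthm}

For $k=1$, it is a known principle that quadratic fillings in the cones give a Dehn function of order $r^{2+o(1)}$, see \cite{Pap96,Dru02}. Theorem~\ref{thm_cones} extends it to all dimensions. Proposition~\ref{prop_thin} decides which of the two values occurs.

\subsection{Optimality}
The losses in Theorems~\ref{thm_main} and \ref{thm_rank} cannot be avoided, and neither can the coarse definition of fillings.

\begin{introthm}\label{thm_examples}
Let $k\ge2$ and $\eps>0$.
\begin{enumerate}
\item There is a complete Riemannian metric on $\R^{k+1}$ with $c(X)\le\frac1{4\pi}+\eps$ and $\beta_k(X)>\frac{k+1}k$.
\item Let $h(v)=v^{\frac{k+1}k+o(1)}$ as $v\to\infty$. There is a complete Riemannian metric on $\R^{k+1}$ with $c(X)\le\frac1{4\pi}$ and with $k$-cycles $z_i$ of mesh at most $1$ such that, for every $b$, the least size of a filling of $z_i$ of mesh at most $b$ grows faster than $h(|z_i|)$. It is not quasi-isometric to any CAT(0) space.
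\item There is a proper geodesic metric on $\R^{k+1}$, inducing the usual topology, such that $\delta_X(r)\le(\frac1{4\pi}+\eps)r^2$ for all $r$ and some Lipschitz $k$-sphere bounds no current of finite mass.
\end{enumerate}
\end{introthm}

\subsection{Motivation and strategy}
The asymptotic cones only see cycles of bounded size. This is enough to subdivide large simplices economically, by an iteration going back to \cite{Gro93,Pap96,Ril03}. It remains to fill a general cycle by few large simplices.

Young \cite{You13} and Basso--Wenger--Young \cite{BWY23} do this by approximating the cycle on all dyadic scales. Their approximations are of Federer--Fleming type and need finite dimension. We use instead the random partitions of Miller--Peng--Xu \cite{MPX13}, in which a small ball is very unlikely to meet many pieces \cite{MPVX15}. They yield approximations in any metric space, at the cost of a logarithm.

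The same partitions collapse every filling with few vertices. Thus a small filling forces a small filling radius, which in turn produces a smaller filling. This gives the gap between $1$ and $\frac{k+1}k$. A related use of the filling radius appears in \cite{DLPS25,LSU25}.

For Theorem~\ref{thm_examples} we inflate the Euclidean metric slightly on many scales, leaving a fine family of rational hyperplanes untouched each time. Curves and discs can run inside these hyperplanes, but top-dimensional chains cannot. Compare \cite[Theorem~1.2]{Wen19}, where area is inflated without changing the asymptotic cone.

\subsection{Further questions}
The number $\eps$ in Theorem~\ref{thm_main} comes from a compactness argument, so we obtain no rate. The Riemannian examples in Theorem~\ref{thm_examples} are not constructed with a cocompact group action.

\begin{quest}
Do the phenomena in parts (1) and (2) of Theorem~\ref{thm_examples} occur in spaces with a geometric group action?
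\end{quest}

Our hypotheses concern fillings by discs. We do not know whether they can be replaced by the corresponding bounds for fillings by integral currents.

\subsection{Organization}
Section~\ref{sec_pre} fixes notation. Section~\ref{sec_coarse} fills cycles by large simplices in arbitrary metric spaces. Section~\ref{sec_sub} derives bounds on $\beta_k$ from subdivisions of large simplices, and Section~\ref{sec_scales} constructs the subdivisions. The asymptotic rank is treated in Section~\ref{sec_rank}, and the inflated metrics in Section~\ref{sec_walls}. The theorems above are proved in Section~\ref{sec_main}.

\section{Basics on metric spaces}\label{sec_pre}

\subsection{Notation}
The integer $k\ge1$ is fixed. Balls are closed unless stated otherwise. Asymptotic cones are ultralimits of $(X,d/r_i,p_i)$ with $r_i\to\infty$ and arbitrary base points $p_i$. The ultrafilter is denoted by $\omega$.

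\subsection{Chains}
We work in the oriented simplicial chain complex of the full simplex with vertex set $X$. The symbol $[x_0,\dots,x_j]$ is alternating and vanishes if two entries agree. A $0$-chain is a cycle if its coefficients add up to zero. Every map $\varphi$ between sets induces a chain map $\varphi_\#$ which does not increase size. We use three standard facts.

\emph{Prisms.} Order the domain of two maps $\varphi,\psi$ totally, and put, for $x_0<\dots<x_j$,
\[P(\varphi,\psi)[x_0,\dots,x_j]=\sum_{l=0}^j(-1)^l[\varphi x_0,\dots,\varphi x_l,\psi x_l,\dots,\psi x_j].\]
Then $\D P(\varphi,\psi)z=\psi_\#z-\varphi_\#z$ for every cycle $z$.

\emph{Carriers.} Let $F,G$ be chain maps, defined on the simplices of a cycle $z$ and their faces, which send vertices to vertices. Suppose that the vertices of $F\si$ and $G\si$ lie in a set $V_\si$ which increases with $\si$. Then $Fz-Gz$ bounds a chain each of whose simplices lies in some $V_\si$.

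\emph{Components.} A cycle of positive dimension is the sum of its connected components. These are cycles, and a component of size $v$ and mesh $r$ has diameter at most $vr$. If $\D w=z$, we may discard the components of $w$ which contain no vertex of $z$. Afterwards, all vertices of $w$ lie within distance $|w|\cdot\mesh w$ of those of $z$.

\subsection{CAT(0) spaces}
We need two results from the literature.

\begin{thm}[{\cite[Theorem~3]{SW}}]\label{thm_SW}
Let $X_i$ be complete length spaces with $\delta_{X_i}(r)\le(1+\eps_i)\frac{r^2}{4\pi}+\eps_i$ for all $r>0$, where $\eps_i\to0$. Then every ultralimit of the $X_i$ is CAT(0).
\end{thm}

\begin{thm}[{\cite[Theorem~A]{Kle99}}]\label{thm_Kleiner}
The geometric dimension of a CAT(0) space is the supremum of all $l$ such that the singular homology group $H_l(U,U')$ is non-zero for some open subsets $U'\subset U$.
\end{thm}

\section{Coarsening cycles}\label{sec_coarse}

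The following lemma is due to \cite{MPX13,MPVX15}. We include its short proof.

\begin{lem}\label{lem_random}
Let $V$ be a finite metric space and $\mu>0$. There is a random map $\pi:V\to V$ with the following properties.
\begin{enumerate}
\item The probability that $\pi$ moves some point by more than $t$ is at most $\#V\cdot e^{-\mu t}$.
\item For $x\in V$, $a>0$ and $j\ge0$, the probability that $\pi$ takes more than $j$ values on $B(x,a)$ is at most $(2a\mu)^j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi_c$, $c\in V$, be independent with $\mathbb P(\xi_c>t)=e^{-\mu t}$ for $t\ge0$. Let $\pi(y)$ be the almost surely unique point $c$ which maximizes $\xi_c-d(y,c)$. Comparison with $c=y$ gives $d(y,\pi y)\le\xi_{\pi y}$, and (1) follows.

For (2), let $j\ge1$ and put $Y_c=\xi_c-d(x,c)$. If $y\in B(x,a)$, then $Y_{\pi y}\ge\max_cY_c-2a$. For a set $J\subsetneq V$ with $j$ elements put $t_J=\max_{c\notin J}Y_c$. If $\pi$ takes more than $j$ values on $B(x,a)$, then the set $J$ which indexes the $j$ largest $Y_c$ satisfies $t_J<Y_c\le t_J+2a$ for all $c\in J$.

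The density of $Y_c$ at $s$ is at most $\mu\,\mathbb P(Y_c>s)$. Hence
\[\mathbb P(t<Y_c\le t+2a)\le2a\mu\,\mathbb P(Y_c>t)\qquad\text{for all }t\in\R.\]
Conditioning on the variables outside $J$, we bound the probability in (2) by
\[(2a\mu)^j\sum_J\mathbb P(Y_c>t_J\text{ for all }c\in J).\]
The events in this sum are disjoint.
\end{proof}

\begin{prop}\label{prop_dyadic}
There is $C=C(k)$ with the following property. Let $V$ be a finite metric space, $z$ a $k$-cycle in $V$ of mesh at most $a$, and $R\ge2$. Assume one of the following:
\begin{enumerate}
\item[(i)] $\#V\le R^k$;
\item[(ii)] $\#V\le R^{k+1}$, and $z$ bounds a chain in $V$ of mesh at most $a$.
\end{enumerate}
Put $L=C\log R$. Then $z=\D(c_0+\dots+c_{I-1})$, where $2^I\le8R$,
\[\mesh c_i\le2^iLa,\qquad|c_i|\le L\,2^{-ik}|z|,\]
and the vertices of $c_i$ lie within distance $2^iLa$ of those of $z$.
\end{prop}

\begin{proof}
Choose $I$ with $4R\le2^I<8R$. Let $\pi_0$ be the identity, and let $\pi_1,\dots,\pi_I$ be independent maps as in Lemma~\ref{lem_random}, with $2a\mu_i=2^{-i}$. Put $c_i=-P(\pi_i,\pi_{i+1})z$, so that $\D\sum c_i=z-(\pi_I)_\#z$.

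The $l$-th term in the prism over $[x_0,\dots,x_k]$ vanishes unless $\pi_i$ takes more than $l$ values and $\pi_{i+1}$ takes more than $k-l$ values on $B(x_0,a)$. By independence, this has probability at most $2^{-ik}$. Thus $\mathbb E|c_i|\le(k+1)2^{-ik}|z|$. By Markov's inequality, with probability at least $\frac34$ we have
\[|c_i|\le4I(k+1)2^{-ik}|z|\qquad\text{for all }i.\]
By Lemma~\ref{lem_random}(1), with probability at least $\frac34$ each $\pi_i$ moves points by at most $2^{i+1}a\log(4I\,\#V)$.

Finally, $(\pi_I)_\#z=0$ with probability at least $\frac34$. In case (i), this holds as soon as $\pi_I$ takes at most $k$ values on every ball $B(x,a)$, which fails with probability at most $R^k2^{-Ik}\le\frac14$. In case (ii), it suffices that $\pi_I$ takes at most $k+1$ values on every such ball, because then it annihilates the given filling of $z$. This fails with probability at most $R^{k+1}2^{-I(k+1)}\le\frac14$.

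Any outcome in all three events has the required properties.
\end{proof}

\section{Subdivisions}\label{sec_sub}

\subsection{Fillings from subdivisions}
Given $a>0$, write $\br\si=\max\{1,\diam\si/a\}$ for a simplex $\si$ in $X$.

\begin{definition}
An \emph{$a$-subdivision} of $X$ is a chain map $T$, defined in degrees at most $k+1$, which fixes all simplices of diameter at most $a$. It has \emph{type $(B,\theta)$} if every $j$-simplex $\si$ satisfies
\[\mesh T\si\le Ba\qquad\text{and}\qquad|T\si|\le B\br\si^{j(1+\theta)}.\]
\end{definition}

\begin{lem}\label{lem_basic}
Let $T$ be an $a$-subdivision and $\alpha\ge k$. Suppose that, for every $(k+1)$-simplex $\si$, the cycle $T\D\si$ bounds a chain of mesh at most $b$ and size at most $B\br\si^\alpha$. If $V\subset X$, $z$ and $R$ are as in Proposition~\ref{prop_dyadic}, then $z$ bounds a chain of mesh at most $b$ and size at most
\[C(k,\alpha)\,B\,(\log R)^{\alpha+2}R^{\alpha-k}|z|.\]
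In particular, for $\beta>\alpha/k$, every $k$-cycle $z$ of mesh at most $a$ bounds a chain of mesh at most $b$ and size at most $C(k,\alpha,\beta)B|z|^\beta$.
\end{lem}

\begin{proof}
Replace every simplex $\si$ of the chains $c_i$ by the given filling of $T\D\si$. The resulting chain has boundary $Tz=z$, and its size is at most
\[\sum_{i<I}L2^{-ik}|z|\cdot B(2^iL)^\alpha\le B\,I\,L^{\alpha+1}(8R)^{\alpha-k}|z|.\]
For the last claim use case (i), with $V$ the vertex set of $z$ and $R=2((k+1)|z|)^{1/k}$.
\end{proof}

\begin{prop}\label{prop_gap}
Suppose that $X$ has an $a$-subdivision of type $(B,\theta)$ for all large $a$. Then $\beta=\beta_k(X)$ satisfies
\[\beta\le(1+\theta)\frac{k+1}k\qquad\text{and}\qquad(\beta-1)\Big(\frac{k+1}k-\beta\Big)\le\theta\beta^2.\]
\end{prop}

\begin{proof}
The first inequality is Lemma~\ref{lem_basic} with $\alpha=(k+1)(1+\theta)$.

For the second, fix $\beta'>\beta$ and $a_0>0$. Choose $a\ge a_0$ so large that there is an $a$-subdivision $T$ of type $(B,\theta)$, and that every $k$-cycle $z$ of mesh at most $a_0$ has a filling of mesh at most $a$ and size $O(|z|^{\beta'})$. Then case (ii) of Proposition~\ref{prop_dyadic} applies to $z$ with $R=O(|z|^{\beta'/(k+1)})$.

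For a $(k+1)$-simplex $\si$, the cycle $T\D\si$ has mesh at most $Ba$ and size $O(\br\si^{k(1+\theta)})$. Since $\beta'>\beta$, the hypothesis of Lemma~\ref{lem_basic} holds with $\alpha=k(1+\theta)\beta'$ and suitable constants. As $a_0$ was arbitrary, that lemma gives
\[\beta\le1+\frac{\beta'}{k+1}\big(k(1+\theta)\beta'-k\big).\]
Let $\beta'\to\beta$ and rearrange.
\end{proof}

\subsection{Iteration}
An \emph{$(r,N)$-refinement} is a chain map $S$, defined on the simplices of dimension at most $k+1$ and diameter at most $Nr$, which fixes those of diameter at most $r$.

\begin{lem}\label{lem_iterate}
Let $E\ge1$, $\La\ge2$ and $r_i=\La^ia$. Suppose that for every $i\ge0$ there is an $(r_i,E\La)$-refinement $S_i$ such that $\mesh S_i\si\le Er_i$ and $|S_i\si|\le\La^{\alpha_j}$ for all $j$-simplices $\si$ in its domain. Then there is an $a$-subdivision $T$ with
\[\mesh T\si\le Ea\qquad\text{and}\qquad|T\si|\le(\La\br\si)^{\alpha_j}.\]
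If the vertices of $S_i\si$ always lie within distance $Dr_i$ of $\si$, then those of $T\si$ lie within distance $2D\diam\si$ of $\si$.
\end{lem}

\begin{proof}
Put $T\si=S_0S_1\cdots S_{i-1}\si$ for any $i$ with $\diam\si\le r_i$. The composition is defined because $Er_l=E\La r_{l-1}$. It does not depend on $i$ because $S_i\si=\si$, and so $T$ is a chain map. The estimates follow by taking $i$ minimal.
\end{proof}

\section{Euclidean scales}\label{sec_scales}

The next notion involves only cycles of bounded size. It can therefore be read off from ultralimits.

\begin{definition}
A number $r>0$ is an \emph{$(A,\tau,v)$-Euclidean scale} of $X$ if the following two conditions hold.
\begin{enumerate}
\item[(a)] If $d(x,y)\le nr$ for a positive integer $n\le v$, then $[y]-[x]$ bounds a chain of mesh at most $Ar$ and size at most $An$.
\item[(b)] For $1\le j\le k$, every $j$-cycle $z$ with $\mesh z\le r$ and $|z|\le v$ bounds a chain of mesh at most $Ar$ and size at most $A|z|^{(1+\tau)(j+1)/j}$.
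\end{enumerate}
\end{definition}

\subsection{Lipschitz connected spaces}

\begin{prop}\label{prop_Lip}
For all $A_0$ and $\tau>0$ there is $A$ such that, in every Lipschitz $k$-connected space $Y$ with constant $A_0$, every $r>0$ is an $(A,\tau,\infty)$-Euclidean scale.
\end{prop}

\begin{proof}
Condition (a) is immediate. In the rest of the proof, $C$ denotes constants depending only on $k$ and $A_0$.

Order $Y$ totally. By induction on $j\le k+1$, choose for every $j$-simplex $\si$ a map $f_\si:\Delta^j\to Y$ with Lipschitz constant at most $C\diam\si$ which sends the vertices, in order, to those of $\si$ and agrees with the maps already chosen on the faces.

Fix $r>0$ and an integer $N\ge1$. The edgewise subdivision cuts $\Delta^j$ into $N^j$ simplices of diameter at most $C/N$, compatibly with faces. Applying $f_\si$ to their vertices defines a chain map $S'$. If $\diam\si\le Nr$, then $\mesh S'\si\le Cr$ and $|S'\si|\le N^j$.

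We correct $S'$ on small simplices. Put $H\si=0$ if $\si$ is a vertex or if $\diam\si>r$. Otherwise, define $H\si$ inductively as the cone from the first vertex of $\si$ over the cycle $S'\si-\si-H\D\si$. The vertices of $H\si$ lie in the image of $f_\si$, so $\mesh H\si\le Cr$. Moreover, $|H\si|\le CN^j$. Hence $S=S'-\D H-H\D$ is an $(r,N)$-refinement with
\[\mesh S\si\le Er\qquad\text{and}\qquad|S\si|\le EN^j\]
for an integer $E=E(k,A_0)$.

Take $N=E\La$, with an integer $\La\ge2$ such that $E^2\le\La^{\tau/2}$. Lemma~\ref{lem_iterate} gives, for every $a>0$, an $a$-subdivision of type $(B,\tau/2)$, where $B=B(k,A_0,\tau)$. Now (b) follows from Lemma~\ref{lem_basic}, applied with $j$ in place of $k$.
\end{proof}

\begin{lem}\label{lem_lift}
For all $A_0$ and $\tau>0$ there is an integer $A$ with the following property. Let $X_i$ be metric spaces and $r_i>0$. Suppose that all ultralimits of subsequences of $(X_i,d/r_i)$ are Lipschitz $k$-connected with constant $A_0$. Then, for every $v<\infty$, the number $r_i$ is an $(A,\tau,v)$-Euclidean scale of $X_i$ for all large $i$.
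\end{lem}

\begin{proof}
Let $A'$ be the constant from Proposition~\ref{prop_Lip} and take $A\ge A'+k+2$. Suppose that (b) fails along a subsequence, for $j$-cycles $z_i$. We may take them connected, because the bound in (b) is superadditive. There are only finitely many combinatorial types. So we may assume that $z_i=(\varphi_i)_\#z$ for a fixed cycle $z$ on a finite set $V$ and injections $\varphi_i:V\to X_i$ with images of diameter at most $vr_i$.

Let $\varphi:V\to Y$ be the ultralimit of the $\varphi_i$. The cycle $\varphi_\#z$ bounds a chain $w$ of mesh at most $A'$ and size at most $A'|z|^{(1+\tau)(j+1)/j}$. Represent each vertex $y$ of $w$, and each $y\in\varphi(V)$, by a sequence $\la_i(y)\in X_i$. Then
\[(\la_i)_\#w+P(\la_i\varphi,\varphi_i)z\]
is a filling of $z_i$. It satisfies the bounds in (b) for $\omega$-almost all $i$, a contradiction. The same argument with $z=[y]-[x]$ proves (a).
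\end{proof}

\subsection{From bounded to unbounded size}

\begin{lem}\label{lem_step}
Let $A,N$ be positive integers and $\tau>0$. There are $C=C(k,A,\tau)$, and $v,D$ depending in addition on $N$, with the following property. If $r,Ar,\dots,A^kr$ are $(A,\tau,v)$-Euclidean scales of $X$, then there is an $(r,N)$-refinement $S$ such that, for $j$-simplices $\si$,
\[\mesh S\si\le A^jr,\qquad|S\si|\le CN^{j(1+\tau)^k},\]
and the vertices of $S\si$ lie within distance $Dr$ of $\si$.
\end{lem}

\begin{proof}
Put $s_1=AN$, $s_{j+1}=A\big((j+2)s_j\big)^{(1+\tau)(j+1)/j}$ and $v=(k+2)s_k$. Then $s_j\le CN^{j(1+\tau)^{j-1}}$ for $j\le k+1$.

Let $S$ fix the simplices of diameter at most $r$, and define it on the others by induction on the dimension. For an edge use (a). For a $(j+1)$-simplex $\si$, the cycle $S\D\si$ has mesh at most $A^jr$ and size at most $(j+2)s_j\le v$. Let $S\si$ be a filling given by (b) at the scale $A^jr$, so that $|S\si|\le s_{j+1}$. Discarding at each step the components which contain no vertex of the boundary gives the last claim.
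\end{proof}

\begin{thm}\label{thm_local}
For every $\theta>0$ there is $\tau>0$, and for every positive integer $A$ there are then $v,B<\infty$, with the following property. If all $r\ge a$ are $(A,\tau,v)$-Euclidean scales of $X$, then $X$ has an $a$-subdivision $T$ of type $(B,\theta)$. Moreover, the vertices of $T\si$ lie within distance $B\diam\si$ of $\si$.
\end{thm}

\begin{proof}
Choose $\tau$ with $(1+\tau)^k<1+\theta$, and put $E=A^{k+1}$. If the integer $\La$ is large, then the refinements of Lemma~\ref{lem_step} with $N=E\La$ satisfy $|S\si|\le\La^{j(1+\theta)}$. Apply Lemma~\ref{lem_iterate}.
\end{proof}

Together with Lemma~\ref{lem_lift} for the constant sequence $X_i=X$, this yields:

\begin{cor}\label{cor_cones}
Let $X$ be as in Theorem~\ref{thm_cones}. For every $\tau>0$ there is an integer $A$ such that, for each $v$, all large $r$ are $(A,\tau,v)$-Euclidean scales. For every $\theta>0$ there is $B$ such that, for all large $a$, there is an $a$-subdivision as in Theorem~\ref{thm_local}.
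\end{cor}

\section{Thin cycles and asymptotic rank}\label{sec_rank}

We call $X$ \emph{$k$-thin} if there is $A_1\ge1$ such that, for every $v$, the following holds for all sufficiently large $r$. Every $k$-cycle $z$ with $\mesh z\le r$ and $|z|\le v$ bounds a chain of mesh at most $A_1r$ whose vertices are vertices of $z$. No bound on the size of this chain is required.

\begin{prop}\label{prop_thin}
Let $X$ be as in Theorem~\ref{thm_cones}. Then $\beta_k(X)<\frac{k+1}k$ if and only if $X$ is $k$-thin.
\end{prop}

\begin{proof}
Suppose that $\beta_k(X)<\beta'<\frac{k+1}k$. Choose $\theta>0$ such that
\[\gamma:=\frac{k(1+\theta)\beta'}{k+1}<1,\]
and fix an $a$-subdivision $T$ as in Corollary~\ref{cor_cones}. Let $z$ be a $k$-cycle with $\mesh z\le r$ and $|z|\le v$, and let $V$ be its vertex set. We keep $v$ fixed and let $r\to\infty$.

The cycle $Tz$ has bounded mesh and size $O(r^{k(1+\theta)})$. It therefore has a filling of bounded mesh with $O(r^{(k+1)\gamma})$ vertices. Apply case (ii) of Proposition~\ref{prop_dyadic} with $R=O(r^\gamma)$. For large $r$ we obtain a filling $w$ of $Tz$ of mesh at most $r$ whose vertices lie within distance $r$ of those of $Tz$, hence within distance $(B+1)r$ of $V$.

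Let $\rho:X\to V$ be a nearest point map. Then $\rho_\#w$ fills $\rho_\#Tz$ and has mesh at most $(2B+3)r$. The identity and $\rho_\#T$ are carried by the sets $V_\si=\{x\in V:d(x,\si)\le2Br\}$. So $z$ bounds a chain in $V$ of mesh at most $(4B+3)r$, and $X$ is $k$-thin.

Conversely, let $X$ be $k$-thin. Choose $\theta>0$ and $p$ with
\[1+\frac1{k+1}+\theta<p<\frac{k+1}k,\]
and let $B$ be given by Corollary~\ref{cor_cones}. We claim that there is $C_1$ such that, for every $v$ and all large $r$:
\begin{itemize}
\item[$(*)$] every $k$-cycle $z$ with $\mesh z\le r$ and $|z|\le v$ bounds a chain of mesh at most $A_1Br$ and size at most $C_1|z|^p$.
\end{itemize}
Indeed, by thinness, case (ii) of Proposition~\ref{prop_dyadic} applies with $a=A_1r$, with $V$ the vertex set of $z$, and with $R=2((k+1)|z|)^{1/(k+1)}$. Lemma~\ref{lem_basic} with $\alpha=(k+1)(1+\theta)$ then gives $(*)$.

Now choose $\tau>0$ and $\alpha'$ with $k(1+\tau)^kp<\alpha'<k+1$. Let $A$ be given by Corollary~\ref{cor_cones}, and let $E\ge A^{k+1}A_1B$ be an integer. For an integer $\La$ and large $r$, let $S$ be the $(r,E\La)$-refinement from Lemma~\ref{lem_step}. For a $(k+1)$-simplex $\si$ with $r<\diam\si\le E\La r$, redefine $S\si$ to be a filling of $S\D\si$ given by $(*)$ at the scale $A^kr$. Then $\mesh S\si\le Er$ and
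\[|S\si|\le C_1\big((k+2)C(E\La)^{k(1+\tau)^k}\big)^p.\]
We fix $\La$ so large that the right hand side is at most $\La^{\alpha'}$.

The modified refinements exist for all large $r$. By Lemma~\ref{lem_iterate}, for all large $a$ there is an $a$-subdivision $T$ with $\mesh T\si\le Ea$ and $|T\si|\le(\La\br\si)^{\alpha'}$ on $(k+1)$-simplices. Lemma~\ref{lem_basic} gives $\beta_k(X)\le\alpha'/k<\frac{k+1}k$.
\end{proof}

\begin{prop}\label{prop_dim}
Suppose that all asymptotic cones of $X$ are CAT(0). Then $X$ is $k$-thin if and only if $\asrk X\le k$.
\end{prop}

\begin{proof}
We first note that a CAT(0) space $Y$ has dimension at most $k$ if and only if $H_k(U)=0$ for all open $U\subset Y$. One direction follows from Theorem~\ref{thm_Kleiner} and $H_k(U)\cong H_{k+1}(Y,U)$. For the other, suppose that $H_l$ vanishes on all open sets, for some $l\ge1$. A class in $H_{l+1}(U)$ is supported in a finite union of open balls contained in $U$. Balls are contractible, so the Mayer--Vietoris sequence and induction on their number show that the class is zero. Thus $H_l$ vanishes on open sets for all $l\ge k$, and Theorem~\ref{thm_Kleiner} applies.

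Iterated geodesic cones define a chain map $\Phi$ from our chains in $Y$ to singular chains, such that $\Phi\si$ lies in the convex hull of $\si$. In the other direction, passing from a singular simplex to its vertices is a chain map.

Let $\asrk X\le k$ and suppose that $X$ is not $k$-thin with $A_1=8$. As in Lemma~\ref{lem_lift}, we find $r_i\to\infty$ and connected counterexamples $(\varphi_i)_\#z$ at the scales $r_i$, where $z$ is a fixed cycle with vertex set $V$. Let $\varphi:V\to Y$ be the limit map to the corresponding cone. We measure distances in $V$ through $\varphi$, so that $z$ has mesh at most $1$.

The singular cycle $\Phi\varphi_\#z$ lies in the open $2$-neighborhood $U$ of $\varphi(V)$, and hence bounds in $U$. Subdivide a filling barycentrically until its simplices have diameter at most $1$. Then apply to the vertices a map $\rho:U\to V$ with $d(u,\varphi\rho u)<2$. The result is a chain in $V$ of mesh at most $5$. Its boundary is $Fz$, where $F$ is a chain map carried by the sets $V_\si=\{x\in V:d(x,\si)\le3\}$. Hence $z$ bounds a chain in $V$ of mesh at most $7$. Its image under $\varphi_i$ has mesh at most $8r_i$ for $\omega$-almost all $i$, a contradiction.

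Conversely, let $X$ be $k$-thin, let $U$ be open in a cone $Y$ with scaling sequence $r_i$, and let $\zeta$ be a singular $k$-cycle in $U$. Given $t>0$, subdivide $\zeta$ into simplices of diameter at most $t$, and let $z$ be the cycle formed by their vertices. Convex hulls are acyclic, so $\zeta$ and $\Phi z$ are homologous in the $t$-neighborhood of the support of $\zeta$.

Represent the finitely many vertices of $z$ by sequences in $X$, and apply thinness at the scale $2tr_i$. This shows that $z$ bounds a chain $w$ on its own vertex set with $\mesh w\le(2A_1+1)t$. For small $t$, both $\Phi w$ and the homology above lie in $U$. Thus $H_k(U)=0$.
\end{proof}

\section{Inflating a cube}\label{sec_walls}

Let $q\ge3$, let $g$ be the Euclidean metric on $\R^q$, and put $Q_0=[0,1]^q$.

We recall a fact about the cone over a closed Lipschitz curve of Euclidean length $L$, with apex on the curve. Its area is at most $L^2/4\pi$, as one sees by developing it into the plane and using the isoperimetric inequality for the signed area. Its area inside a set of diameter $D$ is at most $DL$, because each ray meets that set in length at most $D$.

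\begin{prop}\label{prop_cube}
For every $\eps>0$ there are $M\ge2$, $\kappa>0$, $\ell\ge1$ and an increasing sequence of smooth functions $f_N\ge0$, supported in the interior of $Q_0$, such that the metrics $g_N=e^{2f_N}g$ have the following properties.
\begin{enumerate}
\item Every closed Lipschitz curve of length $L$ bounds a Lipschitz disc of area at most $(\frac1{4\pi}+\eps)L^2$.
\item $\vol_{g_N}(Q_0)\ge M^{\kappa N}$ and $|\nabla f_N|\le\ell M^N$.
\item The distance functions $d_N$ of $g_N$ are equicontinuous on $\R^q\times\R^q$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The construction.} Fix a large integer $n\ge100q$ and put $m=n^2$. Let $\W$ be the union of the hyperplanes $\{x\cdot u=l\}$, where $l\in\Z$ and $u\in\Z^q$ with $0<|u|_\infty\le18m^2$. This set is closed, nowhere dense and $\Z^q$-periodic. Choose a smooth $\Z^q$-periodic function $\psi:\R^q\to[0,1]$ which vanishes near $\W$ but not everywhere. Let $H$ be its Lipschitz constant, and choose an integer $M$ with $\sqrt M\ge\max\{m,8\sqrt q\,H\}$.

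The sets $\W_i=M^{-i}\W$, $i\in\Z$, increase with $i$. For $0\le i\le N$ let $\psi_i(x)=\psi(M^ix)$ on $Q_0$ and $\psi_i=0$ elsewhere. For all other $i$ let $\psi_i=0$. Put
\[f_N=\frac1n\sum_i\psi_i .\]
Note that $\psi_l$ vanishes on $\W_i$ whenever $l\ge i$. The gradient bound in (2) is clear, and the volume bound follows from Jensen's inequality:
\[\int_{Q_0}e^{qf_N}\ge\exp\Big(\frac{q(N+1)}n\int_{Q_0}\psi\Big).\]

For $y\in\R^q$ put $y_i=M^{-i}\lfloor M^iy\rfloor$, rounding each coordinate. The points $y_i$ and $y_{i+1}$ are joined by an edge path of the lattice $M^{-i-1}\Z^q$ of Euclidean length at most $qM^{-i}$. This path lies in $\W_{i+1}$, where $f_N\le(i+1)/n$ for $i\ge0$. Summing over $i$, we see that $|x-y|_\infty\le M^{-i}$ implies $d_N(x,y)\le5q(e^{1/n}/M)^i$. This proves (3).

\emph{The metric near a curve.} Let $\gamma$ be a closed curve of $g_N$-length $L$ and Euclidean diameter $D>0$. Choose $j\in\Z$ with $M^{-j-1/2}<D\le M^{-j+1/2}$, and let $Q$ be the cube of side $4D$ centered at a point of $\gamma$.

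The function $F=\frac1n\sum_{i<j}\psi_i$ is $\frac2nHM^{j-1}$-Lipschitz, so it oscillates by at most $\frac1n$ on $Q$. With $\la=\exp(\min_QF)$ we obtain
\begin{equation}\label{eq_weight}
e^{f_N}\ge\la\ \text{ on }Q,\qquad e^{f_N}\le\la\,e^{(i-j+1)/n}\ \text{ on }Q\cap\W_i\ \text{ for }i\ge j.
\end{equation}
In particular, $L\ge2\la D$.

Put $s=M^{-j-1}<D/m$, and let $t$ be the largest integer multiple of $s$ with $t\le D/m$. Then $t\ge D/2m$. For $y\in\gamma$ let $\hat y=t\lfloor y/t\rfloor$. The edge paths above and \eqref{eq_weight} give $d_N(y,y_{j+1})\le2q\la s$. An edge path of $s\Z^q$ gives $d_N(y_{j+1},\hat y)\le2q\la t$. Hence
\begin{equation}\label{eq_snap}
d_N(y,\hat y)\le4q\la t\le2qL/n^2.
\end{equation}

\emph{Filling the curve.} Cut $\gamma$ into $n$ arcs of $g_N$-length $L/n$ at points $x_1,\dots,x_n$, and put $p_l=\hat x_l$. With indices modulo $n$, we have
\[|p_l-p_{l+1}|\le\frac L{n\la}+2\sqrt q\,t\le\frac L{n\la}\Big(1+\frac{\sqrt q}n\Big).\]
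The vectors $(p_l-p_1)/t$ have integer entries of absolute value at most $3m$. Any two such vectors are orthogonal to a non-zero integer vector with entries at most $18m^2$ in absolute value. To see this, take the cross product of their first three coordinates, the case where it vanishes being easier. Therefore each triangle $p_1p_lp_{l+1}$ lies in $Q\cap\W_{j+1}$.

By \eqref{eq_weight}, the cone from $p_1$ over the polygon $p_1\dots p_n$ has $g_N$-area at most
\[e^{4/n}\Big(1+\frac{\sqrt q}n\Big)^2\frac{L^2}{4\pi}.\]
Join each $x_l$ to $p_l$ by a shortest path. Between $\gamma$ and the polygon there remain $n$ loops. By \eqref{eq_weight} and \eqref{eq_snap}, each has $g_N$-length at most
\[\frac Ln+\frac{4qL}{n^2}+e^{2/n}\Big(1+\frac{\sqrt q}n\Big)\frac Ln\le\frac{3L}n.\]

Let $c_N$ be the supremum, over all closed Lipschitz curves, of the Lipschitz filling area divided by the squared length. It is finite because $g_N$ is bilipschitz to $g$. We have shown that
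\[c_N\le\frac{e^{4/n}}{4\pi}\Big(1+\frac{\sqrt q}n\Big)^2+\frac9n\,c_N .\]
If $n$ was chosen large enough in terms of $q$ and $\eps$, then $c_N<\frac1{4\pi}+\eps$ for all $N$.
\end{proof}

\section{Proofs of the main results}\label{sec_main}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Put $\theta=\eta/8k$. Take $\tau$ from Theorem~\ref{thm_local}, then $A$ from Lemma~\ref{lem_lift} for the connectivity constant of CAT(0) spaces, and then $v$ from Theorem~\ref{thm_local}. We claim that there is $\eps>0$ such that, if $c(X)\le\frac1{4\pi}+\eps$, all large $r$ are $(A,\tau,v)$-Euclidean scales of $X$.

Otherwise there are spaces $X_i$ with $c(X_i)\le\frac1{4\pi}+\frac1i$, each having arbitrarily large scales which are not $(A,\tau,v)$-Euclidean. Since Dehn functions are non-decreasing, there are constants $K_i$ with
\[\delta_{X_i}(r)\le\Big(\frac1{4\pi}+\frac2i\Big)r^2+K_i\qquad\text{for all }r>0.\]
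Choose such a scale $r_i$ with $r_i^2\ge iK_i$. By Theorem~\ref{thm_SW}, all ultralimits of subsequences of $(X_i,d/r_i)$ are CAT(0). This contradicts Lemma~\ref{lem_lift} and proves the claim.

Theorem~\ref{thm_local} and Proposition~\ref{prop_gap} now apply to $X$. They give $\beta:=\beta_k(X)\le\frac{k+1}k+2\theta$. If $\beta\le\frac{k+1}k$, then $\beta-1$ and $\frac{k+1}k-\beta$ are non-negative, with sum $\frac1k$ and product at most $4\theta$. So one of them is at most $8k\theta=\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_cones}]
By Corollary~\ref{cor_cones}, Proposition~\ref{prop_gap} applies for every $\theta>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_rank}]
If $c(X)\le\frac1{4\pi}$, then the cones of $X$ are CAT(0) by Theorem~\ref{thm_SW}. By Theorem~\ref{thm_cones}, $\beta_k(X)$ is $1$ or $\frac{k+1}k$. By Propositions~\ref{prop_thin} and \ref{prop_dim}, it is $1$ exactly if $k\ge\asrk X$.
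\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_examples}]
Put $q=k+1$. We start with (3). The distances $d_N$ from Proposition~\ref{prop_cube} increase, dominate the Euclidean distance and are equicontinuous. So they converge locally uniformly to a proper geodesic metric $d$ which induces the usual topology. The space $X=(\R^q,d)$ is the ultralimit of the spaces $(\R^q,d_N,0)$. Bounds on the Dehn function by a continuous function pass to ultralimits of complete length spaces, also for the inscribed Riemannian area \cite[Theorem~1.3 and Section~1.6]{IW26}. Thus $\delta_X(r)\le(\frac1{4\pi}+\eps)r^2$.

All $f_N$ vanish on $\D Q_0$, so $\D Q_0$ is a Lipschitz sphere in $X$. Suppose that it bounds a current $T$ of finite mass in the sense of \cite{AK00}. The identity $X\to(\R^q,g_N)$ is $1$-Lipschitz. By the constancy theorem, it maps $T$ to the current of integration over $Q_0$. Hence the mass of $T$ is at least $M^{\kappa N}$ for every $N$, which is impossible.

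\emph{The metrics in (1) and (2).} Put $\eps_i=\eps$ in case (1) and $\eps_i=1/i$ in case (2). Let $M_i,\kappa_i,\ell_i$ be the constants of Proposition~\ref{prop_cube} for $\eps_i$. Choose integers $N_i$ so large that $S_i=\ell_iM_i^{N_i}$ satisfies $S_i\ge\ell_i^2$ and $S_i^{\kappa_i/2}\ge i$. Dilating the domain of $f_{N_i}$ by $S_i$ gives a function $u_i$ with $|\nabla u_i|\le1$, supported in a cube $Q_i$ of side $S_i$, such that
\begin{equation}\label{eq_vol}
\int_{Q_i}e^{qu_i}\ge S_i^{\,q+\kappa_i/2}.
\end{equation}

Put $b_i=\sum_{l\le i}\diam Q_l\cdot\max e^{2u_l}$. Translate $Q_i$ into the shell $R_i\le|x|\le2R_i$, where
\[R_i\ge\max\{100R_{i-1},\ 100\diam Q_i,\ ib_i\}.\]
Let $u=\sum u_i$ and $X=(\R^q,e^{2u}g)$.

\emph{The Dehn function.} Let $\gamma$ be a closed curve of length $L$ in $X$, with $R_i/10\le L<R_{i+1}/10$, where $R_0=b_0=0$. Let $U$ be the Euclidean ball of radius $L$ around a point of $\gamma$.

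If $U$ meets no $Q_l$ with $l>i$, then the Euclidean cone over $\gamma$ has area at most $L^2/4\pi+b_iL$ in $X$. For $i\ge1$ we have $b_iL\le10L^2/i$.

If $U$ meets some $Q_l$ with $l>i$, then $U\cup Q_l$ lies in a Euclidean ball of radius $R_l/2$ which meets no other cube. Fill $\gamma$ in the metric $e^{2u_l}g$ and project the disc to this ball. This does not increase its area, and gives a filling in $X$ of area at most $(\frac1{4\pi}+\eps_l)L^2$.

It follows that $c(X)\le\frac1{4\pi}+\lim\eps_i$.

\emph{The cycles.} Triangulate $\D Q_i$ by $O(S_i^k)$ affine simplices of diameter at most $1$. Their vertices form a $k$-cycle $z_i$, which has mesh at most $1$ in $X$ because $u=0$ on $\D Q_i$.

Since $u\ge0$ and $|\nabla u|\le1$, an affine $q$-simplex whose vertex set has diameter at most $b$ in $X$ has volume at most some $C(b)$ in $X$. If $w$ fills $z_i$, then the affine simplices of $w$ cover $Q_i$. By \eqref{eq_vol}, every filling $w$ of mesh at most $b$ therefore satisfies
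\begin{equation}\label{eq_lower}
|w|\ge S_i^{\,k+1+\kappa_i/2}/C(b).
\end{equation}
In case (1), $\kappa_i=\kappa$ is constant, so $\beta_k(X)\ge\frac{k+1}k+\frac\kappa{2k}$. In case (2), we choose $N_i$ so large that in addition $S_i^{k+1+\kappa_i/2}\ge i\,h(|z_i|)$. This is possible because $h(v)=v^{(k+1)/k+o(1)}$.

Finally, in a CAT(0) space, prisms along a geodesic contraction fill a cycle $z$ of mesh at most $a$ and diameter $R\ge a$ by a chain of mesh at most $2a$ and size $O(|z|R/a)$. Up to constants, this property is invariant under quasi-isometries. In $X$ it would give fillings of the $z_i$ of bounded mesh and size $O(S_i^{k+1})$. This contradicts \eqref{eq_lower}, since $S_i^{\kappa_i/2}\to\infty$.
\end{proof}

\end{document}
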